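# A short proof of the local Gross–Prasad conjecture for tempered representations of special orthogonal groups

Claude

*Autonomous unpublished manuscript*

## Introduction

We work over a non-archimedean local field $F$ of characteristic zero and arbitrary residual characteristic. Let $(V,q)$ and $(V',q')$ be quadratic spaces of even dimension $d$ and odd dimension $d'$, with special orthogonal groups $G$ and $G'$. Fix $\nu_0\in F^\times$, and assume that $V'$ and $V\oplus\langle-2\nu_0\rangle$ differ only by hyperbolic planes. Put $\mu=1$ if $G'$ is split and $\mu=-1$ otherwise. To irreducible representations $\sigma$ of $G$ and $\sigma'$ of $G'$, Gross and Prasad [GP2] attach a multiplicity $m(\sigma,\sigma')$. For $d'=d+1$ it is $\dim\mathrm{Hom}_G(\sigma',\sigma)$.

A parameter of $G$ is a tempered orthogonal representation $\varphi$ of the Weil–Deligne group, of dimension $d$, whose determinant $\delta(\varphi)\in F^\times/F^{\times2}$ is the discriminant $\delta(q)=(-1)^{d/2}\det q$. A parameter of $G'$ is a tempered symplectic representation $\varphi'$ of dimension $d'-1$. The *rank* of a parameter is half its dimension. A decomposition $\varphi=\varphi_+\oplus\varphi_-$ into parameters of the same type defines an element $s=(1,-1)$ of the component group of $\varphi$, and every element arises in this way.

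We use the local Langlands correspondence in the form assumed in [W], 4.2–4.4. For $G$ it says the following, and likewise for $G'$.

**(H1)** The tempered dual is the disjoint union of packets $\Pi(\varphi)$. The members $\sigma(\varphi,\epsilon)$ of $\Pi(\varphi)$ are indexed by the characters $\epsilon$ of the component group with $\epsilon(-1)=\mu$. Put $\Theta_s(\varphi)=\sum_\epsilon\epsilon(s)\Theta_{\sigma(\varphi,\epsilon)}$.

**(H2)** On the space with $\mu=1$, the sum $\Theta(\varphi)$ of the characters in the packet is stable. Up to a scalar of modulus $1$, its transfer to twisted $GL(d)$ is the twisted character of $\pi(\varphi)$. For $G'$ one uses $GL(d')$ and $\pi(\varphi'\oplus\mathbf 1)$.

**(H3)** The endoscopic transfer of $\Theta(\varphi_+)\otimes\Theta(\varphi_-)$ is $\gamma(\varphi_+,\varphi_-)\Theta_s(\varphi)$, with $|\gamma(\varphi_+,\varphi_-)|=1$.

The transfer factors are recalled in 1.2. These hypotheses have a weak form, in which representations and parameters of $G$ are taken up to the full orthogonal group; see [A] for quasi-split groups. We only use characters summed over that action, so the proof covers both forms.

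Put
$$E(\varphi,\varphi')=(\delta(\varphi),-1)_F^{\operatorname{rank}\varphi'}\,\varepsilon(1/2,\pi(\varphi)\times\pi(\varphi'),\psi).$$
This is a sign. It is multiplicative in each variable, and trivial when either parameter has the form $\tau\oplus\tau^\vee$ ([GP1]). The formulas $\boldsymbol\epsilon(s)=E(\varphi_-,\varphi')$ and $\boldsymbol\epsilon'(s')=E(\varphi,\varphi'_-)$ therefore define characters of the two component groups.

**Theorem** (Waldspurger). *Assume (H1)–(H3), in the strong or the weak form. The packets can be indexed so that $\gamma=1$ for $G$ and $\gamma=\mu$ for $G'$. With this indexing, $m(\sigma(\varphi,\epsilon),\sigma'(\varphi',\epsilon'))$ equals $1$ if $E(\varphi,\varphi')=\mu$ and $(\epsilon,\epsilon')=(\boldsymbol\epsilon,\boldsymbol\epsilon')$, and equals $0$ otherwise.*

The proof in [W] rests on an integral formula for $m$ ([W1], [W2]) and another for $\varepsilon$ ([W3]). Both come from local trace formulas. Both contain terms at singular elements, built from germ expansions, and these terms must then be carried through endoscopy. Later work on other cases follows the same plan ([BP], [CL], [CLR]), and I know of no different proof of this theorem.

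The proof below uses neither formula, and no local trace formula, weighted orbital integral or germ expansion. Take $d'=d+1$. A cancellation on the space of $p$-adic norms expresses $m$ through traces of congruence projectors (Section 2). We replace these projectors by one kernel that commutes with $G$, made from a highly ramified character. This turns $m$ into an absolutely convergent integral of $\Theta_\sigma\Theta_{\sigma'}$ over *pairs of regular characteristic polynomials* (Section 3). The same argument treats the $\varepsilon$-factor. In these coordinates all four transfer factors are given by one bimultiplicative sign, and the comparison reduces to Fubini's theorem (Section 4).

Several ideas are borrowed.

- The idempotents of Section 2 are modelled on those of Schneider–Stuhler [SS]. The formulas 2.3(1) are analogues of results of Meyer–Solleveld [MS], and the iteration in their proof resembles Bédard's, as used in [Lu].
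- Prasad [P] proposed viewing $m$ as an Euler characteristic; see also [Ch]. Detecting $m$ by integrating matrix coefficients goes back to [II], [W2] and [SV].
- The projection from $G'$ to $G$ through the Cayley transform appears in [N]. The description of the twisted transfer factor by a Weil index is due to Li [Li]. Highly ramified characters are used in the spirit of [JS].
- The identity 4.2(2) has the shape of [W], Proposition 3.3. The adjustment of the indexing in 4.4 follows [W], 4.11–4.12.

## 1. Parametrizations

### 1.1. Notation and results used

Let $\mathfrak o$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $\psi$ a character of conductor $\mathfrak o$. We write $\gamma_\psi$ for the Weil index [We], $q(v)$ for $q(v,v)$, $v^\flat$ for $q(v,\cdot)$, and $e(K)$ for the Haar probability measure of a compact group $K$. Scaling $q$, $q'$ and $\nu_0$ together, we assume $-2\nu_0=1$.

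In (1)–(3), $G\subset G'$ are consecutive special orthogonal groups or consecutive general linear groups, and $\sigma,\sigma'$ are irreducible.

(1) The space of coinvariants $(\sigma\otimes\sigma')_G$ has dimension at most $1$ ([AGRS], [W5]).

(2) For $J\subset G$ compact open, $\sigma'^J$ is finitely generated over the Hecke algebra of $(G,J)$. Indeed, for a spherical pair with finite multiplicities, the compactly supported functions of given level on the homogeneous space form a finitely generated Hecke module ([AAG], Theorem A). Apply this to $G\subset G\times G'$, and use $\sigma'^J=C_c(J\backslash G'/K)\,\sigma'^K$ for small $K$.

(3) If $\sigma,\sigma'$ are tempered, the coefficients of $\sigma'$ restrict to Harish-Chandra Schwartz functions on $G$. Hence the coefficients of $\sigma\otimes\sigma'$ are integrable on $G$. This is the estimate in [II], Proposition 1.1; the computation is the same for linear groups.

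(4) Add $k$ hyperbolic planes to the smaller of $V,V'$, so that its dimension exceeds that of the other by $1$. Replace the representation $\pi$ of the smaller group by $\mathrm{Ind}(\tau\otimes\pi)$, with $\tau$ a unitary supercuspidal representation of $GL(k)$. The multiplicity is unchanged, provided no unramified twist of $\tau$ or $\tau^\vee$ occurs in the cuspidal support of the other representation ([GGP], Theorem 15.1, proved by Mackey theory).

(5) We use the following facts for ordinary and twisted groups ([HC1], [HC2], [C], [Le]). Let $D$ be the absolute value of the Weyl discriminant.

- Characters are locally integrable, and induced characters are given by van Dijk's formula.
- The orbital integrals of a test function are $\ll D^{-1/2}$.
- For $y$ regular and $K$ compact open, the average of $\sigma(kyk^{-1})$ over $k\in K$ has finite rank, and its trace is $\Theta_\sigma(y)$.

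Put $\theta_\sigma=D^{1/2}\Theta_\sigma$. For a tempered representation of a connected group this function is bounded. By (H2) it is also bounded for the twisted characters that we use.

Finally, $m(\sigma,\sigma')$ is unchanged when $\sigma$ is conjugated by $O(V)$, and $\sigma^\vee$ is such a conjugate.

### 1.2. Conjugacy classes and transfer factors

Let $X$ be a skew endomorphism of a quadratic space $(W,q)$ of dimension $2n$ or $2n+1$. It defines a rotation $(1+X)(1-X)^{-1}$ and a bilinear form $q(\cdot,(1+X)\cdot)$. Almost every rotation arises in this way. So does almost every element of the twisted linear group, which is the space of non-degenerate bilinear forms. From now on we ignore proper Zariski closed subsets.

The characteristic polynomial of $X$ is $p(\lambda^2)$ or $\lambda p(\lambda^2)$, with $p$ monic of degree $n$. Put $a=\lambda^2$ and $R=F[\lambda]/p(\lambda^2)$, with the involution $\bar\lambda=-\lambda$. Then $W$ is $R$, or the sum of $R$ and a line. On $R$, the map $X$ is multiplication by $\lambda$, and
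$$q(u,u')=\mathrm{tr}_{R/F}(c\,\bar uu'),\qquad c\in F[a]/p(a)=\textstyle\prod_iF_i .$$
Put $\delta(p)=(-1)^np(0)$. It is the discriminant of $R$. Define a product of Hilbert symbols
$$[p;f]=\textstyle\prod_i(a,f)_{F_i}.$$
It is trivial on norms from $R$, such as $-a$ and $1-a$, and it equals $(\delta(p),f)_F$ for $f\in F^\times$. Replacing $c$ by $cf$ multiplies the Hasse invariant of $R$ by $[p;f]$ ([Mi]).

Endoscopic classes correspond to factorizations $p=p_+p_-$. The transfer factor is
$$[\,p_-\,;\,-2\nu\,p(0)\,c\,\dot p(a)\,],\tag{1}$$
where $\dot p$ is the derivative. In odd dimension, $\nu$ is a non-zero value of $q$ on the line. In even dimension, $\nu=1$ for the orthogonal group and $\nu=-1$ for the twisted group. For twisted groups one takes $p_-=p$. The form attached to $X$ then corresponds to the rotations with polynomial $p$ in odd dimension, and to their negatives in even dimension.

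These are the factors of [W4], Proposition 1.10, normalized as in the hypotheses of [W]. They are written there in terms of $x=(1+\lambda)/(1-\lambda)$, its characteristic polynomial $P$ and, in the twisted case, $c(1+\lambda)$. To obtain (1), substitute
$$P(1)=\frac{4^np(0)}{p(1)},\qquad P(-1)=\frac{4^n}{p(1)},\qquad \dot P(x)x^{1-n}=\frac{4^n\lambda\dot p(a)}{(1-a)^{n-1}p(1)}.$$

Call $p$ *split* if $a$ is a square in every $F_i$. Then $p(\lambda^2)=(-1)^nf(\lambda)f(-\lambda)$ for some polynomial $f$. Hence (1) is unchanged when a split factor is added, and transfer commutes with parabolic induction. In the even orthogonal group, $x\mapsto-x$ replaces $\lambda$ by $\lambda^{-1}$. This multiplies (1) by the constant $(\delta(p_+),\delta(p_-))_F$.

For a parameter $\varphi$ of either type, let $\theta_\varphi(p)$ be the sum of the values of $D^{1/2}\Theta(\varphi)$ on the stable classes with polynomial $p$. For orthogonal $\varphi$ it vanishes unless $\delta(p)=\delta(\varphi)$. In that case we define $\theta^-_\varphi$ in the same way from $x\mapsto\Theta(\varphi)(-x)$.

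### 1.3. Pairs of polynomials

Let $\dim V=2n\geq2$ and $V'=V\oplus Fv_0$, with $q'(v_0)=1$. A skew endomorphism of $V'$ has the form
$$X'=\begin{pmatrix}X&\beta\\-\beta^\flat&0\end{pmatrix}.$$
The polynomials $p$ of $X$ and $p'$ of $X'$ satisfy
$$\frac{p'(a)}{p(a)}=1+q(\beta,(a-X^2)^{-1}\beta),\qquad \frac{p(a)}{a\,p'(a)}=q'(v_0,(a-X'^2)^{-1}v_0).\tag{1}$$
Use $\beta$ and $v_0$ as cyclic vectors and take residues. The invariants of 1.2 are
$$2c=\frac{p'(a)}{\dot p(a)}\ \text{ for }X,\qquad 2c'=\frac{p(a)}{a\,\dot p'(a)}\ \text{ and }\ \nu=\frac{p(0)}{p'(0)}\ \text{ for }X'.\tag{2}$$
Thus isomorphism classes of quadruples $(V,q,X,\beta)$ correspond bijectively to pairs $(p,p')$.

**Lemma.** *For $p,p'$ of any degrees $n,n'$, we have $[p;(-1)^{n'}p'(a)]=[p';p(0)p(a)]$. This sign $\eta(p,p')$ is multiplicative in each variable, and trivial if $p$ or $p'$ is split. If $n=n'$, it is the sign $\mu$ of the space $V'$ attached to $(p,p')$.*

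*Proof.* Both expressions are bimultiplicative, and trivial if $p$ or $p'$ is split. We may therefore assume $n=n'$, and show that each equals $\mu$. Recall Euler's identities: the trace of $a^j/\dot p(a)$ is $0$ for $0\le j<n-1$, and $1$ for $j=n-1$.

Replace $2c$ by $(-1)^n/\dot p(a)$. Then $1,\lambda,\dots,\lambda^{n-2},\lambda^{n-1}+v_0$ span an isotropic subspace, so $V'$ becomes split. The Hasse invariant has been multiplied by the first expression.

Similarly, replace $p(a)$ by $p(0)$ in $c'$, keeping $\nu$. Then $1,\dots,\lambda^{n-1}$ span an isotropic subspace of $V'=F[\lambda]/\lambda p'(\lambda^2)$. The Hasse invariant has been multiplied by the second expression. $\square$

Substituting (2) in 1.2(1) gives the following transfer factors, where $\delta=\delta(p)$ and $\delta_\pm=\delta(p_\pm)$:
$$\begin{array}{c|c|c|c}SO(V)&SO(V')&\text{twisted }GL(V)&\text{twisted }GL(V')\\ \hline(\delta_+,\delta_-)_F\,\eta(p_-,p')&\eta(p,p'_-)&(\delta,-1)_F\,\eta(p,p')&\eta(p,p')\end{array}\tag{3}$$

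### 1.4. Measures

Let $dp$ be $|p(0)\operatorname{disc}p|^{-1/2}$ times the Haar measure on the coefficients of $p$. Multiplication of polynomials locally preserves these measures.

The measures below come from algebraic volume forms, so identities between them can be checked over $\bar F$. They hold up to positive constants that depend on the dimension but not on $q$. In dimension $j$ we have
$$\begin{array}{lll}\text{rotations:}&dx=|p(1)|^{1-j}dX,&D(x)=|p(1)|^{2-j}D(X),\\ \text{bilinear forms:}&dx=|p(1)|^{-j}dX\,dq,&D(x)=|p(1)|^{1-j}D(X).\end{array}\tag{1}$$
Here $dq$ is the invariant measure on non-degenerate symmetric forms.

In the situation of 1.3, the quotient of $dX\,d\beta$ by the Haar measure of $SO(V)$ is
$$D(X)^{1/2}D(X')^{1/2}\,dp\,dp'.\tag{2}$$
To see this, diagonalize $X$. Weyl's formula gives $D(X)\,dp$, where $D(X)=|\operatorname{disc}p|$. Modulo the torus, $d\beta$ is the Haar measure on the residues $p'(a_i)/\dot p(a_i)$ at the roots $a_i$ of $p$. This is $D(X)^{-1/2}$ times the Haar measure on the coefficients of $p'$, and the latter is $D(X')^{1/2}dp'$.

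Call a function of $(p,p')$ *logarithmic* if it is $\ll(1+\sum|\log|f_j||)^k$ for some $k$ and finitely many non-zero rational functions $f_j$.

(3) If $\frac12<s,s'<1$, the product of $|p(1)|^{-s}|p'(1)|^{-s'}$ with a logarithmic function is integrable for $dp\,dp'$.

Indeed, the polynomials $p$ are covered by finitely many Cartan subspaces $\prod F_i$. On each of them $dp$ is a Haar measure and $|p(1)|=\prod|1-\delta_iz_i^2|_{F_i}$. On the compactification $\prod\mathbb P^1(F_i)$, the density $|p(1)|^{-s}dp$ lies in $L^{1+\epsilon}$ for some $\epsilon>0$. Logarithms of rational functions lie in every $L^k$ with $k<\infty$. Now apply Hölder's inequality.

## 2. A Lefschetz formula

### 2.1. The two cases

In Sections 2 and 3, $\dim V=2n\ge2$ and $V'=V\oplus Fv_0$. We treat two cases together. Each comes with a quadratic space $(\mathcal V,Q)$ and a $G$-equivariant rational map $\kappa:\mathcal V\to G'$. We put $\rho=1+Q$ and $(v,z)=Q(v+z)-Q(v)-Q(z)$.

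*Orthogonal case.* Here $q'(v_0)=1$, $\tilde G=G=SO(V)$, $G'=SO(V')$, $Z=\{1\}$ and $(\mathcal V,Q)=(V,q)$. The element $\kappa(v)$ is the rotation attached to $X'$ for $X=0$ and $\beta=v$. Equivalently, it is conjugation by $1+vv_0$ in the Clifford algebra.

*Twisted case.* Here $G=GL(V)$, $G'=GL(V')$, and $Z$ is the centre of $G'$. The space $\tilde G$ of non-degenerate forms on $V$ embeds in that of $V'$ by $y\mapsto y\oplus\langle1\rangle$. We take $\mathcal V=V\oplus V^*$, $Q(v,v^*)=v^*v$ and
$$\kappa(v,v^*)=\begin{pmatrix}1&0\\v^*&1\end{pmatrix}\begin{pmatrix}1&v\\0&1\end{pmatrix}.$$

In both cases $d\kappa$ gives a $\tilde G$-stable decomposition $\mathfrak g'=\mathfrak g\oplus\mathcal V\oplus\mathfrak z$. Let $\sigma,\sigma'$ be irreducible and tempered. In the twisted case they are $\pi(\varphi)$ and $\pi(\varphi'\oplus\mathbf 1)$, extended unitarily to the twisted groups. Let $m$ be the trace of any element of $\tilde G$ on $(\sigma\otimes\sigma')_G$.

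In the orthogonal case, $m=m(\sigma,\sigma')$. In the twisted case,
$$m=u(\varphi)u'(\varphi')E(\varphi,\varphi'),\qquad |u(\varphi)|=|u'(\varphi')|=1.\tag{1}$$
Indeed, the Rankin–Selberg integral at $1/2$ is a non-zero invariant form on the two Whittaker models. On each model, the bilinear form with identity matrix acts by $W(g)\mapsto W(w\,{}^tg^{-1})$, up to a scalar of modulus $1$. Here $w$ is an antidiagonal matrix of alternating signs. By the functional equation [JPSS], these operators multiply the integral by $\varepsilon(1/2,\sigma\times\sigma',\psi)$, up to central signs. The $L$-factors cancel by self-duality. Finally, this $\varepsilon$-factor is $E(\varphi,\varphi')$ times a number of modulus $1$ that depends only on $\varphi$.

### 2.2. Norms and idempotents

Consider the space of additive norms on $V$ ([GI]). A basis $(e_i)$ defines an apartment, consisting of the norms $\alpha(\sum t_ie_i)=\min(\operatorname{val}t_i+x_i)$ with $x\in\mathbb R^{2n}$. Any two norms lie in a common apartment, and the segment joining them does not depend on it. The hyperplanes $x_i\in\mathbb Z$ and $x_i-x_j\in\mathbb Z$ make the space a locally finite simplicial complex. A bilinear form $y$ acts on it by $(y\alpha)(v)=\alpha^*(y(v,\cdot))$, where $\alpha^*$ is the dual norm.

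Let $\mathcal B$ be this complex in the twisted case, and the fixed set of the involution $q$ in the orthogonal case. Its *cells* are its non-empty intersections with open simplices. They are again open simplices.

The group $G$ acts on the cells with compact open stabilizers $G_A$ and finitely many orbits. For the orthogonal case of the last assertion, move a self-dual norm into a fixed bounded set by $GL(V)$. This moves $q$ into a compact set of non-degenerate symmetric forms, on which a compact open subgroup of $GL(V)$ has open orbits.

Write $A\le B$ if $A$ is a face of $B$. Let $AB$ be the cell entered first by a segment going from a point of $A$ to a point of $B$. In an apartment, the sign on $AB$ of the equation of a hyperplane is its sign on $A$ if that is non-zero, and its sign on $B$ otherwise. Consequently
$$A\le AB,\qquad B\le B'\Rightarrow AB\le AB',\qquad A\le A'\le AB\Rightarrow A'B=AB.\tag{1}$$
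A subcomplex is called *convex* if it is stable under this product.

For $W=V$, $V^*$ or $\mathrm{End}(V)$, let $\Lambda_A(W)$ be the lattice on which the norm induced by $\alpha\in A$ is strictly positive. For $\mathfrak{so}(V)$, take the image of $\Lambda_A(\mathrm{End}\,V)$ under $X\mapsto X-X^*$. For $\mathfrak z$, take a fixed lattice. Direct sums now define $\Lambda_A(\mathcal V)$ and $\Lambda_A(\mathfrak g')$. Coordinates in an apartment show that
$$\Lambda_A\subset\Lambda_{AB}\subset\Lambda_A+\Lambda_B .$$
Let $L_A\subset\mathcal V$ be the dual of $\Lambda_A(\mathcal V)$ for $(\ ,\ )$. It follows that, for each $v\in\mathcal V$, the cells with $v\in L_A$ form a convex subcomplex.

For $k$ large, $K_A^k=\exp(\varpi^k\Lambda_A(\mathfrak g'))$ is a group. We have $\Lambda_{AB}=\Lambda_A+(\Lambda_{AB}\cap\Lambda_B)$, so the Campbell–Hausdorff formula gives $K^k_{AB}=K^k_A(K^k_{AB}\cap K^k_B)$. The same holds for the groups $K_A^k\cap G$. Let $e_A$ denote $\sigma'(e(K_A^k))$, or $\sigma(e(K_A^r\cap G))$ with $r$ large, or their tensor product. These are orthogonal projections of finite rank, and
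$$ye_Ay^{-1}=e_{yA}\quad(y\in\tilde G),\qquad e_{AB}\,e_B=e_A\,e_B.\tag{2}$$
In particular $e_Ae_B=e_B$ if $A\le B$.

### 2.3. Two cancellations

Put $\mathrm{sgn}_C(y)=(-1)^{\dim C^y}$ if $yC=C$, and $\mathrm{sgn}_C(y)=0$ otherwise.

**Lemma.** *(i) Let $x$ be a vertex. The sum of $(-1)^{\dim A}$ over the cells $A$ with $Ax=C$ is $1$ if $C=x$, and $0$ otherwise.*

*(ii) For $y\in\tilde G$, there is a map $A\mapsto A^+\ge A$ such that*
$$\mathrm{tr}(ye_{A^+})=\mathrm{tr}(ye_A),\qquad\sum_{A^+=C}(-1)^{\dim A}=\mathrm{sgn}_C(y).$$
*It is $G$-equivariant in $(y,A)$, and it preserves every $y$-stable convex subcomplex.*

*Proof.* Identify the faces of $C$ with non-empty sets of vertices. Let $b_z$ be the barycentric coordinates on the affine span of $C$. They are multiples of equations of our hyperplanes.

Suppose that $AB=C$ for some $A$. Then $B$ lies in the span of $C$, in a common apartment. Let $C_0$ be the set of vertices $z$ with $b_z\le0$ on $B$. The faces $A$ with $AB=C$ are exactly those containing $C_0$. Since $\sum b_z=1$, we have $C_0\ne C$. Moreover $C_0$ is empty only if $B=C$. Taking $B=x$ proves (i).

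For (ii), put $A_0=A$ and $A_{i+1}=A\cdot yA_i$. By 2.2(1), this sequence increases and $A_{i+1}=A_i\cdot yA_i$. Let $A^+$ be its final value. By 2.2(2),
$$\mathrm{tr}(ye_{A_{i+1}})=\mathrm{tr}(e_{A_{i+1}}ye_{A_i})=\mathrm{tr}(e_{A_{i+1}}e_{yA_i}y)=\mathrm{tr}(e_{A_i}e_{yA_i}y)=\mathrm{tr}(ye_{A_i}).$$

Fix a cell $C$ of the form $A^+$. Then $A\cdot yC=C$, so we may define $C_0$ using $B=yC$. For vertices $z,z'$ of $C$, draw an arrow $z\to z'$ if $z'\notin C_0$ and $b_{z'}(yz)>0$. A face $A$ satisfies $A^+=C$ exactly when it contains $C_0$ and every vertex can be reached from $A$ along arrows.

Suppose that $C_0$ contains a vertex $z$. The coordinates of $yz$ sum to $1$, and those indexed by $C_0$ are $\le0$. So there is an arrow $z\to z'$. Adding or removing $z'$ is then a sign-reversing involution on the faces with $A^+=C$, and the sum is $0$.

If $C_0$ is empty, then $yC=C$ and the arrows are $z\to yz$. We are summing over the sets that meet every cycle of $y$. With $j$ cycles, the sum is $(-1)^{j-1}=\mathrm{sgn}_C(y)$. $\square$

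Let $Y$ be a finite convex subcomplex, and let $P_Y$ be the orthogonal projection onto the sum of the images of the $e_x$, for $x$ a vertex of $Y$. Then
$$P_Y=\sum_{A\in Y}(-1)^{\dim A}e_A,\qquad\mathrm{tr}(yP_Y)=\sum_{A\in Y}\mathrm{sgn}_A(y)\,\mathrm{tr}(ye_A)\quad\text{if }yY=Y.\tag{1}$$
Indeed, by (i) and the relation $e_Ae_x=e_{Ax}e_x$, the alternating sum is the identity on the image of each $e_x$. It is self-adjoint, with image in their sum, so it equals $P_Y$. The second formula follows from (ii).

### 2.4. The formula

For $y\in\tilde G$, put $f_A(y)=\mathrm{sgn}_A(y)\,\mathrm{tr}\big(\sigma(y)e(K_A^r\cap G)\big)$. This is a test function. Write $\sum^*_A$ for a sum over representatives of the $G$-orbits of cells, weighted by $\mathrm{vol}(G_A)^{-1}$.

**Proposition.** *For $r$ and $k$ large,*
$$m=\sum_A\nolimits^*\mathrm{tr}\,\sigma'\big(f_A*e(K_A^k)\big).$$

*Proof.* Let $\Pi=\sigma\otimes\sigma'$, with the tensor product idempotents. Let $\mathrm{pr}:\Pi\to\Pi_G$ be the quotient map, and fix a vertex $x$. For $r,k$ large, $\mathrm{pr}(e_x\Pi)=\Pi_G$.

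The operator $b=\sum^*_A(-1)^{\dim A}e_A$ has finite rank. By 1.1(3), the integral $I(u)=\int_Gb\,\Pi(g)u\,dg$ converges absolutely, and it factors through $\Pi_G$. For $u\in e_x\Pi$, Lemma 2.3(i) gives
$$\mathrm{pr}\,I(u)=\int_G\mathrm{pr}\big(\Pi(g)^{-1}b\,\Pi(g)u\big)\,dg=\sum_{\text{all }A}(-1)^{\dim A}\mathrm{pr}(e_Au)=\mathrm{pr}(u).$$
So $I$ induces a section of $\mathrm{pr}$, and therefore
$$m=\int_{\tilde G}\mathrm{tr}(b\,\Pi(y))\,dy=\sum_A\nolimits^*(-1)^{\dim A}\int_{\tilde G}\mathrm{tr}(\Pi(y)e_A)\,dy .$$
This is an absolutely convergent integral over pairs $(y,A)$ modulo $G$. Sum first over the fibres of $(y,A)\mapsto(y,A^+)$, and apply Lemma 2.3(ii). $\square$

## 3. Integrals over pairs of polynomials

### 3.1. An invariant kernel

Let $U=1+4\varpi\mathfrak o$. It consists of squares. Let $\chi$ be a unitary character of $F^\times$ of conductor $3l$, with $l$ large. Choose $\zeta_0$ such that $\chi(1+x)=\psi(\zeta_0x)$ for $\operatorname{val}x\ge3l/2$.

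Put $w=\chi\cdot\mathbf 1_{tU}$, where $t\in F^\times$ is arbitrary in the orthogonal case and $t=1$ in the twisted case. Give $\mathcal V$ its self-dual measure. Let $\Phi$ be the image under $\kappa$ of $w(\rho(v))\,dv$. It is a measure on $G'$ that commutes with $GZ$. Let $\Phi_{A,N}$ be the part of $\Phi$ coming from $v\in\varpi^{-N}L_A$. Put $J_A^k=K_A^k\cap GZ$, and
$$\Gamma=\gamma_\psi(\zeta_0Q)\,|\zeta_0|^{-\dim\mathcal V/2}\ \text{ if }t\in U,\qquad\Gamma=0\ \text{ otherwise}.$$

**Lemma.** *Fix a large integer $k_0$. For $l$ large, independently of $t$, and for all $A$ and all $k\ge2l$,*
$$e(J_A^l)*\Phi*e(K_A^k)=e(J_A^l)*\Phi_{A,k-3l},\tag{1}$$
$$\Phi*e(K_A^{k_0})=\Gamma\,e(K_A^{k_0}).\tag{2}$$

*Proof.* We first write $\kappa(v)\kappa(z)=h\,\kappa(v')$ with $h\in GZ$.

In the orthogonal case, put $\Delta=1-(v,z)+Q(v)Q(z)$. In the Clifford algebra,
$$(1+vv_0)(1+zv_0)=(1-vz)(1+v'v_0),\qquad v'=\frac{(1-zv)(v+z)}{\Delta},\qquad\frac{\rho(v')}{\rho(v)}=\frac{\rho(z)}{\Delta},$$
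and $h$ is conjugation by $1-vz$.

In the twisted case, write the two arguments as $(v,v^*)$ and $(z,z^*)$. Put $\Delta=1+z^*v$ and $\rho=1+v^*v$. Then $h=\mathrm{diag}(1+vz^*,\Delta^{-1})$, and the new argument is $(v/\Delta+z,\ \Delta(v^*+\rho z^*))$. The value of $\rho$ is multiplied by $\Delta(1+v^*z/\rho+z^*z)$.

Now let $j\ge2l$, let $v\in\varpi^{3l-j-1}L_A$ satisfy $\rho(v)\in tU$, and let $z\in\varpi^j\Lambda_A(\mathcal V)$. Then $\|z\|\ll|\varpi|^{2l}$ and $\|v\|\|z\|\ll|\varpi|^{3l}$. In both cases the formulas give, for $l$ large,
$$h\in J_A^l,\qquad v'-v\in\varpi^{3l-j}L_A,\qquad\rho(v')/\rho(v)\equiv1+(v,z)\pmod{\varpi^{3l}}.\tag{3}$$

The measure $e(J_A^l)*\Phi$ has a density on $G'$. Its value at $h\kappa(v)$, for $h\in J_A^l$, is a constant times $w(\rho(v))$. Indeed, in these coordinates the Haar measure of $G'$ involves only a power of $|\rho(v)|=|t|$.

We have $K_A^j=\kappa(\varpi^j\Lambda_A)J_A^j$, with the product measure. Consider the set where $v\in\varpi^{3l-j-1}L_A$, and its subset where $v\in\varpi^{3l-j}L_A$. By (3), right translation by $\kappa(z)J_A^j$ preserves both. It multiplies the density by $\psi(\zeta_0(v,z))$. This character of $z$ is trivial exactly on the subset. So $e(K_A^j)$ fixes the part of the measure on the subset, and kills the part on the difference of the two sets. Applying this for all $j\ge k$ proves (1).

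Take $k=2l$ in (1) and convolve with $e(K_A^{k_0})$. For $l$ large, $K_A^{k_0}$ contains $J_A^l$ and $\kappa(\varpi^lL_A)$. This gives (2) with the constant $\int_{\varpi^lL_A}w(\rho(v))\,dv$. That constant is $0$ if $t\notin U$. Otherwise it is the Gauss integral $\int_{\varpi^lL_A}\psi(\zeta_0Q(v))\,dv=\Gamma$. $\square$

### 3.2. A truncated integral

Fix $r$ as in 2.4, large enough that $f_A$ is right invariant under $K_A^r\cap G$ and that $J_A^r\cap Z$ acts trivially on $\sigma'$.

**Proposition.** *For $l$ large, for all $t$ and all $N\ge0$,*
$$\Gamma m=\sum_A\nolimits^*\int_{\tilde G}\int_{\varpi^{-N}L_A}f_A(y)\,w(\rho(v))\,\Theta_{\sigma'}(y\kappa(v))\,dv\,dy .$$

*Proof.* By 1.1(2), there is a $k_0$ with the following property. Every vector $u$ of $\sigma'$ fixed by some $J_A^r$ is a finite sum of vectors $u_i$ fixed by groups $K_{x_i}^{k_0}$, where the $x_i$ are vertices. Take $l\ge r$ as in Lemma 3.1.

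For $k\ge2l$, put $\Psi_k=e(J_A^r)*\Phi*e(K_A^k)$. By 3.1(1), it equals $e(J_A^r)*\Phi_{A,k-3l}$, so it has compact support.

Let $u$ be fixed by $J_A^rK_A^k$, and write $u=\sum u_i$ as above. Choose $j\ge k$ such that $K_A^j$ lies in every $K_{x_i}^{k_0}$. By 3.1(2),
$$\sigma'(\Psi_k)u=\sigma'(\Psi_j)u=\sum_i\sigma'\big(\Psi_j*e(K_{x_i}^{k_0})\big)u_i=\Gamma\sum_i\sigma'(e(J_A^r))u_i=\Gamma u .$$
Since $\Psi_k$ is right invariant under $J_A^rK_A^k$, we obtain $\sigma'(\Psi_k)=\Gamma\sigma'(e(J_A^rK_A^k))$. With $k=N+3l$, Proposition 2.4 now reads $\Gamma m=\sum^*_A\mathrm{tr}\,\sigma'(f_A*\Psi_k)$. This is the assertion. $\square$

### 3.3. Sums over fixed cells

From now on $L_A$ denotes the lattice $L_A\cap V$. Let $y\in\tilde G$ be attached to $(q,X)$ as in 1.2, and put $y_0=(1+X)(1-X)^{-1}$. In the twisted case $y$ exchanges $V$ and $V^*$ in $\mathcal V$, and its square acts on $V$ by $y_0$. Let $\mathbf 1_b(p)$ be $1$ if all eigenvalues of $y_0$ are units, and $0$ otherwise.

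A generic $v\in V$ identifies $V$ with $R$. The form $q$ in the orthogonal case, or the form $y$ in the twisted case, becomes $\mathrm{tr}(c_v\bar uu')$ for some $c_v\in R$. Let $\ell(y,v)$ be $1$ plus the sum of the absolute values of the valuations of the components of $c_v$ and of the discriminant of $y_0$.

**Lemma.** *Let $O_N(y,v)$ be the sum of $f_A(y)$ over the cells with $yA=A$ and $v\in\varpi^{-N}L_A$.*

*(i) The number of these cells is $\ll D(y)^{-1/2}(N+\ell(y,v))^n$.*

*(ii) There is a constant $c_0$ such that $O_N(y,v)=\mathbf 1_b(p)\Theta_\sigma(y)$ for $N\ge c_0\,\ell(y,v)$.*

*Proof.* If $\mathbf 1_b(p)=0$, then $y$ fixes no cell. Assume $\mathbf 1_b(p)=1$.

*The limit.* The vectors $y^iv$ span a $y$-stable lattice $M\subset\mathcal V$. The cells with $M\subset\varpi^{-N}\Lambda_A(\mathcal V)^\vee$, the dual lattice being as in 2.2, form a finite convex subcomplex $Y_N$. It is stable under $y$ and under the stabilizer $K$ of $M$ in $G$. By 2.3(1),
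$$O_N(y,v)=\mathrm{tr}(\sigma(y)P_{Y_N}).$$
Since $P_{Y_N}$ commutes with $K$, we may replace $\sigma(y)$ by its average under $K$-conjugation. This average has finite rank and trace $\Theta_\sigma(y)$. The $Y_N$ exhaust $\mathcal B$, so the images of the $P_{Y_N}$ exhaust $\sigma$. Thus $O_N(y,v)=\Theta_\sigma(y)$ for all large $N$.

*The bound.* Let $T=\{t\in R:t\bar t=1\}$ be the centralizer of $y$. Then
$$O_N(y,v)=\sum_{A\bmod T,\ yA=A}\frac{f_A(y)}{\mathrm{vol}(T_A)}\;\mathrm{vol}\{t\in T:\varpi^Nt\in L_A\}.\tag{1}$$
The finite sum $\sum\mathrm{vol}(T_A)^{-1}$ is an orbital integral of a fixed test function. So it is $\ll D(y)^{-1/2}$.

The lattice $L_A$ is an $\mathfrak o[y_0]$-module. It therefore lies between $\operatorname{disc}(y_0)\mathfrak a$ and $\mathfrak a$, where $\mathfrak a=\mathfrak o_RL_A$ is a fractional ideal. It is also self-dual for $\mathrm{tr}(c_v\bar uu')$, up to a bounded factor. So the valuations of $\mathfrak a\bar{\mathfrak a}$ are $O(\ell)$. After moving $A$ by $T$, we have
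$$\varpi^j\mathfrak o_R\subset L_A\subset\varpi^{-j}\mathfrak o_R,\qquad 0\le j\le c_0\,\ell(y,v).$$
The last volume in (1) is then $\ll(N+\ell)^n$. This proves (i).

*The threshold.* The torus $T$ is the product of a compact group and of groups $\{(t,t^{-1}):t\in F_i^\times\}$. Let $N\ge j$, and push the Haar measure forward by $t\mapsto\varpi^Nt\bmod\varpi^j\mathfrak o_R$. The compact factor goes to $0$. In any other factor, at most one of the two coordinates is non-zero. There the image measure is independent of $N$ away from $0$, and its mass at $0$ is affine in $N$. Hence (1) is a polynomial in $N$ for $N\ge c_0\ell$. Being eventually constant, it is constant in that range. $\square$

### 3.4. The orthogonal case

Put
$$\omega(p)=\mathbf 1_b(p)\,\chi(p(1))^{-1}|p(1)|^{-3/4},\qquad\omega'(p')=\chi(p'(1))\,|p'(1)|^{-3/4},\qquad g(\delta)=\gamma_\psi(\zeta_0\langle-1,\delta\rangle).$$
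The anisotropic form of dimension $4$ has Weil index $-1$. Therefore
$$\gamma_\psi(\zeta_0q)=\mu\,g(\delta(q)),\qquad g(\delta_+\delta_-)=(\delta_+,\delta_-)_F\,g(\delta_+)g(\delta_-).\tag{1}$$
For a pair $(p,p')$, let $y$ and $x$ be the rotations attached to $X$ and $X'$ in 1.3. Let $y^+$ be a conjugate of $y$ by a reflection.

**Proposition.** *For $l$ large and every $t\in F^\times$, consider the absolutely convergent integral*
$$\iint\big(\theta_\sigma(y)+\theta_\sigma(y^+)\big)\,\theta_{\sigma'}(x)\,\omega(p)\,\omega'(p')\,dp\,dp'$$
*over the pairs with $\delta(p)=\delta(q)$, $\eta(p,p')=\mu$ and $p'(1)/p(1)\in tU$. It equals $b\,\mu\,g(\delta(q))\,m(\sigma,\sigma')$ if $t\in U$, and $0$ otherwise. The constant $b>0$ depends only on $n$ and $\chi$.*

*Proof.* Compute the last row of $1+x=2(1-X')^{-1}$ and the Schur complement of its last entry. One finds
$$x=y\kappa(v),\qquad\beta=(1+X)v,\qquad\rho(v)=p'(1)/p(1).$$
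Integrating first along $G$-orbits in Proposition 3.2 gives
$$\Gamma m=\int_{G\backslash(G\times V)}O_N(y,v)\,\Theta_{\sigma'}(x)\,w(\rho(v)).$$
By 1.3, there are two $G$-orbits above each pair with $\delta(p)=\delta(q)$ and $\eta(p,p')=\mu$. By 1.4(1) and 1.4(2), the quotient measure is
$$|\rho(v)|^{n+1/4}\,|p(1)p'(1)|^{-3/4}\,D(y)^{1/2}D(x)^{1/2}\,dp\,dp'.$$
By Lemma 3.3, $D(y)^{1/2}O_N(y,v)\ll\ell(y,v)^n$ uniformly in $N$. This bound is logarithmic, by 1.3(2). By 1.4(3), we may therefore let $N\to\infty$ under the integral. $\square$

### 3.5. The twisted case

For parameters $\varphi,\varphi'$ of any ranks, put
$$Z(\varphi,\varphi')=g(\delta(\varphi))^{-1}\iint\eta(p,p')\,\theta_\varphi(p)\,\theta_{\varphi'}(p')\,\omega(p)\,\omega'(p')\,dp\,dp'.$$
Define $Z^-$ in the same way with $\theta_\varphi^-$. Both integrals converge absolutely.

**Proposition.** *If $\varphi$ and $\varphi'$ have rank $n$ and $l$ is large, then*
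$$Z^-(\varphi,\varphi')=b'\,u(\varphi)\,u'(\varphi')\,E(\varphi,\varphi').$$
*Here $b'>0$ depends only on $n$ and $\chi$. The factors $u,u'$ have modulus $1$, and each depends only on $\chi$ and the parameter shown.*

*Proof.* We apply Proposition 3.2 with $\chi^{-1}$ in place of $\chi$. Thus $w=\chi^{-1}\mathbf 1_U$. Since $Q$ is hyperbolic, $\Gamma>0$.

*Change of variables.* Write $y=q(\cdot,(1+X)\cdot)$ and $v^*=y(v-z,\cdot)$, with $z\in V$. If $yA=A$, the truncation becomes $v,z\in\varpi^{-N}L_A$. We have $dv\,dv^*=dv\,dz$, when each measure on the right is normalized by the factor $|\det y|^{1/2}$. Put
$$v_*=\tfrac12(1-X)z,\qquad\beta=(1+X)v_*,\qquad\rho_*=1-q(v_*).$$
Then $z=(1+y_0)v_*$ and $\rho=\rho_*+q(v-v_*)$.

The form $x=y\kappa(v,v^*)$ has matrix $\begin{pmatrix}y&yv\\v^*&\rho\end{pmatrix}$. Replacing $v_0$ by $v_0-v$ shows that its class depends only on $(y,z)$. At $v=v_*$ the matrix is $\begin{pmatrix}y&q\beta\\-\beta^\flat&\rho_*\end{pmatrix}$.

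Let $p''$ be the second polynomial that 1.3 attaches to $(q,X,\beta)$. The polynomial $p'$ of $x$ then satisfies
$$p'=p+(p''-p)/\rho_*,\qquad\rho_*=2-p''(1)/p(1)=p(1)/p'(1).$$
For fixed $p$, the map $p''\mapsto p'$ is projective, with Jacobian $\rho_*^{-n-1}$. So the $G$-orbits of pairs $(y,z)$ correspond bijectively to pairs $(p,p')$. We have $dz=|p(1)|^{-3/2}d\beta$ up to a constant. By 1.4, the quotient measure is
$$|p(1)p'(1)|^{-1}D(y)^{1/2}D(x)^{1/2}\,dp\,dp'.\tag{1}$$
Proposition 3.2 says that $\Gamma m$ is the integral, for this measure, of
$$\Theta_{\sigma'}(x)\sum_{yA=A,\ z\in\varpi^{-N}L_A}f_A(y)\,W_{A,N},\qquad W_{A,N}=\int_{\varpi^{-N}L_A}w\big(\rho_*+q(v-v_*)\big)\,dv .\tag{2}$$

*The Gauss integral.* We claim that, uniformly in $A$, $N$, $y$ and $z$,
$$|W_{A,N}|\ll|p(1)|^{1/2}\quad\text{and}\quad|W_{A,N}|\ll|p'(1)|^n.\tag{3}$$
We also claim that, for $N\gg1+|\operatorname{val}p(1)|$ and up to a positive constant,
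$$W_{A,N}=\gamma_\psi(-\zeta_0q)\,|p(1)|^{1/2}\,w(\rho_*)\,\mathbf 1_{\varpi^{-N}L_A}(v_*).\tag{4}$$

Write $w(s)=\int\hat w(\zeta)\psi(\zeta s)\,d\zeta$. Since $w(s+s')=w(s)\psi(-\zeta_0s'/s)$ for $s\in U$ and $\operatorname{val}s'\ge2l$, the function $\hat w$ is supported in $-\zeta_0U$. Put
$$M=\varpi^{-N}L_A,\qquad M^\perp=\{v:2\zeta_0q(v,M)\subset\mathfrak o\},\qquad I(\zeta)=\int_M\psi(\zeta q(v-v_*))\,dv .$$
Then $W_{A,N}=\int\hat w(\zeta)\psi(\zeta\rho_*)I(\zeta)\,d\zeta$. In a basis of $L_A$, the matrices $y^{\pm1}$ and $q$ are bounded, and $|\det q|\asymp|p(1)|^{-1}$.

In the range of (4) we have $M^\perp\subset2M$. If $v_*\notin M$, translation by $M^\perp$ shows that $I(\zeta)=0$. If $v_*\in M$, then $I(\zeta)$ is given by Weil's formula. This proves (4).

For any $N$, we have $|I(\zeta)|^2\le\mathrm{vol}(M)\,\mathrm{vol}(M\cap M^\perp)$. Hence
$$|W_{A,N}|\ll\min\big(|p(1)|^{1/2},|\varpi|^{-2nN}\big)\ll\min\big(|p(1)|,|\varpi|^{-2N}\big)^n.\tag{5}$$
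Suppose $W_{A,N}\ne0$. Translation by $2(M\cap M^\perp)$ shows that $v_*=v_1+v_2$, with $2v_1\in M$ and $2v_2\in M^\perp$. Dilating $v-v_1$ by an element of $U$ shows that $\psi(-\zeta q(v_2))I(\zeta)$ is invariant under multiplication of $\zeta$ by squares of elements of $U$. So the integral in $\zeta$ forces $|\rho_*+q(v_2)|\ll1$. The vector $qv_2$ is $O(\varpi^N)$, so Cramer's rule gives $|q(v_2)\det q|\ll|\varpi|^{2N}$. Therefore
$$|p'(1)|^{-1}\asymp|\rho_*\det q|\ll\max\big(|p(1)|^{-1},|\varpi|^{2N}\big).$$
Together with (5), this proves (3).

*The limit.* Once $N$ exceeds a logarithmic function, (4) turns the sum in (2) into a multiple of $O_N(y,v_*)$, and Lemma 3.3(ii) evaluates it. For smaller $N$, use Lemma 3.3(i) with the vector $z$, together with (3). Fix $0<\epsilon<1/(2n)$. For all $N$, the product of (1) and (2) is bounded by a fixed logarithmic function times
$$|p(1)|^{-(1+\epsilon)/2}\,|p'(1)|^{-1+n\epsilon}\,dp\,dp'.$$
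By 1.4(3) we may pass to the limit. Up to a positive constant,
$$m=\iint_{p'(1)/p(1)\in U}\gamma_\psi(-\zeta_0q)\,\theta_\sigma(y)\,\theta_{\sigma'}(x)\,\omega(p)\,\omega'(p')\,dp\,dp'.$$

In this integral $\rho_*$ is a square. After rescaling $v_0$, the forms $y$ and $x$ are those attached to $(p,p')$ in 1.3. By (H2), 1.3(3) and 3.4(1), the first three factors are
$$\eta(p,p')\,g(\delta(p))^{-1},\qquad\eta(p,p')\,\theta^-_\varphi(p),\qquad\eta(p,p')\,\theta_{\varphi'}(p'),$$
up to constants of the kind allowed in the statement. We obtain the part of $Z^-(\varphi,\varphi')$ where $p'(1)/p(1)\in U$.

The other cosets of $U$ contribute zero. To see this, apply Proposition 3.4, on each space of discriminant $\delta(\varphi)$, to the transfers of $\Theta(\varphi)(-\,\cdot)$ and $\Theta(\varphi')$. We conclude by 2.1(1). $\square$

## 4. Proof of the theorem

### 4.1. Reduction to equal ranks

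Return to the spaces of the introduction. Let $\Sigma$ and $\Sigma'$ be the transfers of $\Theta(\varphi_+)\otimes\Theta(\varphi_-)$ and $\Theta(\varphi'_+)\otimes\Theta(\varphi'_-)$. By (H3) they are virtual tempered characters. Extend $m$ bilinearly. We shall prove
$$\mu\,m(\Sigma,\Sigma')=\boldsymbol\epsilon(s)\,\boldsymbol\epsilon'(s')\,\frac{1+\mu E(\varphi,\varphi')}2.\tag{1}$$

Let $\tau$ be a tempered representation of a linear group, which we identify with its parameter. For a parameter $\varphi$ of either type, we have:

(2) $\Theta(\varphi\oplus\tau\oplus\tau^\vee)$ and $\mathrm{Ind}(\tau\otimes\Theta(\varphi))$ define the same function of $p$.

Indeed, transfer commutes with induction. By (H2), the two functions therefore differ by a scalar of modulus $1$. Both come from non-zero positive combinations of irreducible characters, so the scalar is $1$.

Consequently, adding $\tau\oplus\tau^\vee$ to $\varphi_+$ replaces $\Sigma$ by $\mathrm{Ind}(\tau\otimes\Sigma)$, after summing over the action of the orthogonal group. The same holds for $\varphi'_+$ and $\Sigma'$. The right side of (1) does not change. For $\tau$ chosen as in 1.1(4), the left side does not change either. Repeating this operation, we may assume $d=2n\ge2$ and $d'=2n+1$.

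### 4.2. Two identities

Fix $n$. The rest of the proof of 4.1(1) involves finitely many parameters, which do not depend on $\chi$. Choose one $\chi$ that is ramified enough for all of them.

Recall that $\eta$ is trivial on split polynomials. By 4.1(2) and van Dijk's formula, adding $\mathbf 1\oplus\mathbf 1$ to $\varphi$ multiplies both $Z$ and $Z^-$ by $\alpha=2\int\omega(p)\,dp$, the integral being over split polynomials of degree $1$. Adding $\mathbf 1\oplus\mathbf 1$ to $\varphi'$ multiplies both by the analogous number $\alpha'$. Proposition 3.5, for the trivial parameters of rank $n$, gives $|\alpha\alpha'|^n=b'\ne0$. Put
$$S(\varphi,\varphi')=\alpha^{-\operatorname{rank}\varphi}\,\alpha'^{-\operatorname{rank}\varphi'}\,Z(\varphi,\varphi'),$$
and define $S^-$ likewise. These numbers are unchanged when $\mathbf 1\oplus\mathbf 1$ is added to either parameter, and $S(0,0)=1$. For ranks at most $n$, Proposition 3.5 gives
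$$S^-(\varphi,\varphi')=u(\varphi)u'(\varphi')E(\varphi,\varphi'),\qquad|u(\varphi)|=|u'(\varphi')|=1.\tag{1}$$

Now apply Proposition 3.4 to $\Sigma$ and $\Sigma'$, and sum over the cosets $tU$. Express the condition $\eta(p,p')=\mu$ by the factor $\frac12(1+\mu\,\eta(p,p'))$. Expanding the two transfers gives an integral over $(p_+,p_-,p'_+,p'_-)$. By 1.3(3), the product of this factor with the two transfer factors is
$$\tfrac12(\delta_+,\delta_-)_F\big(\eta(p_+,p'_-)\,\eta(p_-,p'_+)+\mu\,\eta(p_+,p'_+)\,\eta(p_-,p'_-)\big).$$
The measures and the weights $\omega,\omega'$ are multiplicative. The Hilbert symbol is absorbed by $g$, by 3.4(1). Fubini's theorem gives
$$\mu\,m(\Sigma,\Sigma')=\frac C2\big(S(\varphi_+,\varphi'_-)S(\varphi_-,\varphi'_+)+\mu\,S(\varphi_+,\varphi'_+)S(\varphi_-,\varphi'_-)\big),\tag{2}$$
where $C$ depends only on $n$ and $\chi$. By 1.2, the same formula holds up to a sign with $\Sigma(-\,\cdot)$ and $S^-$ in place of $\Sigma$ and $S$.

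### 4.3. Computation of $S$

Let $\varphi,\varphi'$ have rank $n$, and take the spaces with $\mu=1$. Write $m_{\epsilon,\epsilon'}$ for the multiplicities in $\Pi(\varphi)\times\Pi(\varphi')$. Let $z_\epsilon=\pm1$ be the scalar by which $-1$ acts on $\sigma(\varphi,\epsilon)$.

Insert 4.2(1) in the version of 4.2(2) with $S^-$. The two terms carry the same product of factors $u,u'$. Hence, for all $s$ and $s'$,
$$\Big|\sum_{\epsilon,\epsilon'}\epsilon(s)\epsilon'(s')\,z_\epsilon\,m_{\epsilon,\epsilon'}\Big|=|C|\,\frac{1+E(\varphi,\varphi')}2.$$
Parseval's formula gives
$$\sum m_{\epsilon,\epsilon'}^2=|C|^2\,\frac{1+E(\varphi,\varphi')}2.$$
For $d=0$ and $d'=1$ the multiplicity is $1$. Applying the operation of 4.1 to that case $2n$ times, with characters of $GL(1)$, produces parameters of rank $n$ with $\sum m_{\epsilon,\epsilon'}=1$. So $|C|=1$. The multiplicities are non-negative integers, so in general $\sum m_{\epsilon,\epsilon'}=(1+E(\varphi,\varphi'))/2$.

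Now take $\varphi_-=\varphi'_-=0$ in 4.2(2). Since $\mu=1$, both transfers are the identity, and we get
$$C\big(S(\varphi,0)\,S(0,\varphi')+S(\varphi,\varphi')\big)=1+E(\varphi,\varphi').$$
Taking both parameters trivial gives $C=1$. Taking one of them trivial gives $S(\varphi,0)=1$ and $S(0,\varphi')=1$. It follows that
$$S(\varphi,\varphi')=E(\varphi,\varphi').$$
This holds for parameters of rank $n$, and therefore for all ranks at most $n$. Substitute it in 4.2(2), now for either value of $\mu$. The multiplicativity of $E$ gives 4.1(1).

### 4.4. The indexing and the conclusion

By (H3), the identity 4.1(1) reads
$$\mu\,\gamma(\varphi_+,\varphi_-)\,\gamma(\varphi'_+,\varphi'_-)\sum_{\epsilon,\epsilon'}\epsilon(s)\epsilon'(s')\,m_{\epsilon,\epsilon'}=\boldsymbol\epsilon(s)\boldsymbol\epsilon'(s')\,\frac{1+\mu E(\varphi,\varphi')}2.\tag{1}$$
If the constants are $1$ for $G$ and $\mu$ for $G'$, Fourier inversion on the component groups gives the multiplicities stated in the theorem. It remains to show that the constants can be given these values.

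Call two parameters *partners* if $m$ is not identically zero on the product of their packets. Every parameter with a non-empty packet has a partner on a suitable space. Here we may rescale $q'$, which does not affect the hypotheses for $G'$.

- If $\mu=1$, take the zero parameter and use (1).
- If $\mu=-1$ and the given space has dimension at least $3$, take a hyperplane in it as the second space. When the given space is $V$, it has dimension at least $4$ and represents $2\nu_0$, so this is possible. When it is $V'$, choose the hyperplane with discriminant $\ne1$. A coefficient that is non-zero at $1$ restricts to a non-zero Schwartz function on the smaller group. By the Plancherel formula it pairs non-trivially with a tempered coefficient. This pairing is a non-zero invariant form.
- If $\mu=-1$ and $d=2$, take $d'=3$. Both groups are compact, and a partner exists.

Let $\varphi,\varphi'$ be partners. Take $\varphi_-=\varphi'_-=0$ in (1). We find that $E(\varphi,\varphi')=\mu$, that exactly one pair $(\epsilon_0,\epsilon'_0)$ has non-zero multiplicity, and that
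$$\gamma(\varphi,0)\,\gamma(\varphi',0)=\mu.\tag{2}$$
Letting $\varphi_-$ vary gives $\gamma(\varphi_+,\varphi_-)=\gamma(\varphi,0)\,(\boldsymbol\epsilon\epsilon_0)(s)$. The character $\boldsymbol\epsilon\epsilon_0$ is trivial at $-1$. After translating the indexing of $\Pi(\varphi)$ by it, $\gamma(\varphi_+,\varphi_-)=\gamma(\varphi,0)$ for all decompositions. The same argument applies to $G'$.

On a quasi-split group, the transfer with $\varphi_-=0$ is the identity, so $\gamma(\varphi,0)=1$ by positivity. This covers the split groups $G'$, and the groups $G$ with $\mu=1$ or $\delta(q)\ne1$. A parameter of a non-split $G'$ has a partner with $\delta(q)\ne1$, so (2) gives $\gamma(\varphi',0)=-1$. For the remaining groups $G$, (2) then gives $\gamma(\varphi,0)=1$. This completes the proof of the theorem. $\square$
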